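\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\PP}{\mathbf P}
\newcommand{\FF}{\mathbf F}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}

\title{On varieties of high degree covered by lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the projective varieties connected by chains of general lines
whose degree is maximal or close to maximal. Let $X$ be such a variety, of
dimension $n$ and with arbitrary singularities, and let $r$ be the dimension
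of the cone of lines through a general point. Then $\deg X\le n!/r!$. If
$\deg X$ exceeds the fraction $1-1/((r+1)^n+1)$ of this bound, then $X$ is a
projection of a complete flag variety $G/B$ (for $r=1$) or of a Segre product
$\PP^r\times G/B$ (for $r\ge2$). For threefolds we obtain the whole list of
Mezzetti and Portelli, with no reducedness assumption on the Fano scheme.
\end{abstract}

\section*{Introduction}

Apart from the plane, the smooth quadric is the only surface with two lines
through a general point. One would like to know which varieties take its
place in higher dimension.

A first series of candidates consists of the Segre products of projective
lines. A larger one consists of the complete flag varieties $\FF=G/B$ of
semisimple groups, in their minimal embeddings. If $\dim\FF=n$, then $\FF$
has degree $n!$ and spans $\PP^{2^n-1}$, and the number of lines through each
point is the rank of $G$.

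\smallskip

B.~Segre \cite{Se} described the $n$-folds whose lines depend on at least
$2n-3$ parameters. The next case for threefolds is that of a finite number
$\mu$ of lines through a general point. Following work of Baldassarri,
Mezzetti and Portelli \cite{MP} proved:

\emph{Let $X\subset\PP^4$ be a threefold with $1<\mu<\infty$ which is not
birationally a quadric bundle. If its Fano scheme of lines is generically
reduced, then $X$ is a cubic, or a projection of an intersection of two
quadrics, of a linear section of $\mathbf G(1,4)$, of a hyperplane section of
$\PP^2\times\PP^2$, or of $\PP^1\times\PP^1\times\PP^1$.}

In particular $\mu\le6$ and $\deg X\le6$. Both inequalities have been
considered in higher dimension. Landsberg \cite{La} showed that $\mu\le n!$
whenever $\mu$ is finite. To bound the degree, one has to set aside the
analogues of scrolls and quadric bundles. Let $\cC_x\subset T_xX$ be the cone
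of vectors tangent to the lines of $X$ through a general point $x$, and let
$\cF$ be the foliation that these cones generate by linear spans and
brackets. Hwang \cite[Propositions 7 and 8]{Hw} proved:

\emph{The leaves of $\cF$ are algebraic. If $\cF$ has rank $n=\dim X$, then
$\deg X\le n^n$.}

We call $X$ \emph{line-connected} if $\cF$ has rank $n$. Every variety
covered by lines is thus birationally fibred by line-connected ones, and the
lines through a general point lie in its fibre.

\smallskip

Our purpose is to extend the classification itself to every dimension and to
families of lines of every size, for the degrees at the top of the possible
range. We put $r=\dim\cC_x$. The largest covering family of lines has
dimension $n+r-2$, and $r=1$ means that $\mu$ is finite. Here is our main
result.

\begin{thm}\label{main}
Let $X\subset\PP^N$ be an irreducible, line-connected complex projective
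variety of dimension $n$ and degree $d$. Then $d\le n!/r!$. If
\begin{equation}\label{range}
d>\Big(1-\frac1{(r+1)^n+1}\Big)\frac{n!}{r!},
\end{equation}
then we are in one of these cases:
\begin{enumerate}
\item $r=1$, and $X$ is a birational projection of a complete flag variety of
dimension $n$;
\item $r\ge2$, and $X$ is a birational projection of the Segre product
$\PP^r\times\FF$, where $\FF$ is a complete flag variety of dimension $n-r$.
\end{enumerate}
In both cases $d=n!/r!$ if and only if the centre of projection does not meet
the variety being projected.
\end{thm}

Conversely, these projections are line-connected, and by the inequality they
have the stated $r$ as soon as $d>n!/(r+1)!$. So the theorem is a
characterization in the range (\ref{range}), and the bound is attained for
all $n$ and $r$. For fixed $r$, the length of the range grows faster than any
exponential in $n$. We do not know the best possible factor in (\ref{range}).
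For $r=1$ and $n\ge3$ it is at least $5/6$ (Example \ref{ex}).

In dimension three all degrees can be treated, and the hypothesis on the Fano
scheme disappears.

\begin{thm}\label{three}
Let $X\subset\PP^N$ be an irreducible threefold with $1<\mu<\infty$, not
birationally fibred by quadric surfaces. Then $X$ is the image, under a
finite birational projection, of one of the following:
\begin{enumerate}
\item a cubic in $\PP^4$, with $\mu\le6$;
\item a complete intersection of two quadrics in $\PP^5$, with $\mu\le4$;
\item a section of $\mathbf G(1,4)\subset\PP^9$ by a $\PP^6$, with $\mu\le3$;
\item a smooth hyperplane section of $\PP^2\times\PP^2$, with $\mu=2$;
\item $\PP^1\times\PP^1\times\PP^1$, with $\mu=3$.
\end{enumerate}
\end{thm}

This covers, for instance, the secant variety of the rational normal quartic,
whose Fano scheme is not generically reduced \cite{MP}. The step from Theorem
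\ref{main} to Theorem \ref{three} is classical adjunction theory, in the
spirit of \cite{Fu}.

\smallskip

The proofs use reduction modulo $p$. They are modelled on the theorem of
Andersen \cite{An} and Haboush \cite{Ha} that the Frobenius direct image of
$\OO_\FF(p-1)$ is trivial. Flag varieties are recognized in the end through
the theorem of Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski
\cite{OSWW}, in the form given in \cite{OSW}.

In \S\,1 we bound the number of sections of a vector bundle in terms of its
splitting on rational curves. In \S\,2 we bound the degree, and show that a
high degree forces the adjoint systems to be large. Section 3 treats the case
$r=1$, including threefolds, and \S\,4 treats the case $r\ge2$.

\medskip
\noindent\textbf{Notation and conventions}

\begin{enumerate}
\item Varieties are irreducible. For $X\subset\PP^N$, we denote by $Z\to X$ a
resolution of singularities, by $H$ the pull-back of the hyperplane class,
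and by $K$ the canonical class of $Z$.

\item A \emph{birational projection} is a linear projection which is
birational on the given variety. Its centre may be empty, or may meet the
variety. It preserves the degree exactly when the centre misses the variety.
So the last sentence of Theorem \ref{main} follows from the rest.

\item $\FF=G/B$ is a complete flag variety, possibly a point, embedded by the
line bundle $\OO(1)$ with $\omega_\FF=\OO(-2)$. It is projectively normal,
$h^0(\OO(j))=(j+1)^{\dim\FF}$ for $j\ge0$, and $H^1(\OO_\FF)=0$. Its lines
are the fibres of the $\PP^1$-fibrations $G/B\to G/P_i$, and their classes
form a basis of $N_1(\FF)$. See \cite{BK}.

\item Finitely many complex varieties, maps and sheaves are defined over some
finitely generated $\ZZ$-algebra. A \emph{reduction} of these data is their
geometric fibre over a closed point in a sufficiently small dense open subset
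of its spectrum. The ground field of the reduction is $\kappa$, and its
characteristic is $p$. Every large prime occurs. Integrality, normality,
smoothness, birationality and intersection numbers are preserved. The number
of sections of a vector bundle cannot decrease, and can be kept unchanged for
finitely many bundles chosen in advance.

\item In characteristic $p$, the letter $q$ denotes a power of $p$, and $F$
is the $q$-th power Frobenius map. We ignore Frobenius twists of
$\kappa$-vector spaces. The symbol $o(q^n)$ refers to $q\to\infty$ on a fixed
reduction.
\end{enumerate}

\section{Preliminary results}

In \S\,4 we shall meet rational curves which are not given as lines, so we
work in a wider setting. Let $Z$ be a smooth projective variety of dimension
$n\ge1$. A \emph{web} on $Z$ consists of an affine variety $Y$, an \'etale
map $u:Y\to Z$, and finitely many morphisms
\[
\gamma_i:Y\times\PP^1\to Z,\qquad \gamma_i(y,0)=u(y),
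\]
subject to the following condition: the vector fields
$\delta_i=\partial_t\gamma_i|_{t=0}$ on $Y$ are nonzero and, together with
their iterated brackets, span $T_Y$. We shrink $Y$ freely. Webs then pass to
every smooth projective birational model, and to reductions.

The \emph{curves} of the web are the maps $c=\gamma_i(y,\cdot)$ with $y$
general. Moving $y$ gives sections of $c^*T_Z$ which span it at $t=0$. Hence
$c^*T_Z$ is globally generated. Since $dc\ne0$, we get $K\cdot c\le-2$. A
vector bundle has \emph{type $\le k$} if its pull-back to each curve of the
web is a sum of line bundles of degree $\le k$.

If $X$ is line-connected, its resolution carries a web of lines, for which
$H$ has type $\le1$. Indeed, after an \'etale base change $u:Y\to X_{sm}$ we
can choose sections $v_i$ of the cones $\cC_x$ which generate their linear
span. We then set $\gamma_i(y,t)=u(y)+tv_i(y)$ in an affine chart.

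\smallskip

Let $A=\OO(Y)$. Since $u$ is \'etale, $\gamma_i$ lifts to $Y$ on the formal
neighbourhood of $t=0$. This gives ring homomorphisms
\[
\varphi_i:A\to A[[t]],\qquad \varphi_i(f)=\sum_{b\ge0}D_{i,b}(f)\,t^b,
\qquad D_{i,0}=\mathrm{id},\quad D_{i,1}=\delta_i .
\]
Let $\cE$ be a vector bundle of type $\le k$. Shrink $Y$ so that $u^*\cE$ is
trivial and each $\gamma_i^*\cE$ is a sum of line bundles pulled back from
$\PP^1$. Compare the two trivializations along $t=0$. We find matrices $Q_i$
over $A[[t]]$, congruent to the identity modulo $t$, such that
\begin{equation}\label{poly}
Q_i^{-1}\varphi_i(\sigma)\ \text{ is polynomial in $t$ of degree $\le k$,
for all }\sigma\in H^0(\cE).
\end{equation}

In the rest of this section the ground field is $\kappa$.

\begin{lemma}\label{indep}
Let $\cK\supset\kappa$ be a field, and let $\varphi_i:\cK\to\cK[[t]]$ be
$\kappa$-algebra homomorphisms with $\varphi_i(f)\equiv f \pmod t$. Assume
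that only the elements of $\kappa$ are fixed by all the $\varphi_i$. Let
$s_1,\dots,s_l\in\cK$ be linearly independent over $\kappa$. Suppose that for
each $i$ there is $Q_i\in1+t\cK[[t]]$ such that all the
$Q_i^{-1}\varphi_i(s_j)$ are polynomials of degree $<q$. Then the $s_j$ are
linearly independent over $\cK^q$.
\end{lemma}

\begin{proof}
Suppose not, and take a relation $\sum f_j^qs_j=0$ with the fewest nonzero
terms. We may assume $f_1=1$. Apply $\varphi_i$ and divide by $Q_i$. The
series $\varphi_i(f_j)^q$ involves only powers of $t^q$. The polynomial
$Q_i^{-1}\varphi_i(s_j)$ has degree $<q$ and constant term $s_j$. So the
coefficient of $t^{bq}$ gives
\[
\sum_j D_{i,b}(f_j)^q\,s_j=0,
\]
where $D_{i,b}$ again denotes the coefficient of $t^b$ in $\varphi_i$. For
$b>0$ this relation is shorter, hence trivial. Thus the $f_j$ are fixed by
all the $\varphi_i$ and lie in $\kappa$, a contradiction.
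\end{proof}

\begin{cor}\label{inj}
Let $Z$ carry a web, and let $M$ be a line bundle of type $\le q-1$. Then a
basis of $H^0(M)$ is linearly independent over $\kappa(Z)^q$. Equivalently,
$H^0(M)\otimes\OO_Z\to F_*M$ is injective.
\end{cor}

\begin{proof}
If $f\in\kappa(Y)$ is fixed by the $\varphi_i$, it is killed by the
$\delta_i$ and by their brackets. So $df=0$ and $f=g^p$, where $g$ is again
fixed. Repeating the argument gives $f\in\kappa$. Now apply Lemma \ref{indep}
and (\ref{poly}).
\end{proof}

The next statement is our main technical tool. The graded ring in its proof
is an algebraic form of the nilpotent approximation of sub-Riemannian
geometry \cite{Be}.

\begin{prop}\label{bundle}
Let $Z$ carry a web, let $\cE$ be a vector bundle of type $\le k$ with
$k\ge0$, and let $\cG\subset\cE$ be a coherent subsheaf of rank $s$. Then
$h^0(\cG)\le s(k+1)^n$.
\end{prop}

\begin{proof}
We may assume that (\ref{poly}) holds and that $u^*\cG$ is spanned by the
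first $s$ basis vectors of $u^*\cE$. Fix $y\in Y$.

\smallskip\noindent\textbf{Step 1.} \emph{A graded ring.}
Each word $w=(i_1,\dots,i_l)$ defines a ring homomorphism
\[
\psi_w:A\to\kappa[[t_1,\dots,t_l]],\qquad
\psi_w(f)=\sum_b(D_{i_1,b_1}\cdots D_{i_l,b_l}f)(y)\,t_1^{b_1}\cdots t_l^{b_l}.
\]
Put $v(f)=\min_w\operatorname{ord}\psi_w(f)$. Inserting letters in a word
cannot increase the order, and any two words are subwords of a third. Hence
$v(fg)=v(f)+v(g)$. The set $\{v=\infty\}$ is therefore a prime ideal. It is
stable under the $\delta_i$, and so under all vector fields. The subvariety
it defines is tangent to every vector field, so the ideal is zero.

Thus $v$ is a valuation, and $\bar A=\operatorname{gr}_vA$ is a graded domain
with $\bar A_0=\kappa$. Its transcendence degree is at most $n$, because
algebraically independent initial forms come from algebraically independent
elements of $A$.

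Give $t$ degree $1$. Since $v(D_{i,b}f)\ge v(f)-b$, the map $\varphi_i$
induces a graded homomorphism $\bar\varphi_i:\bar A\to\bar A[t]$, with
coefficients $\bar D_{i,b}$. By the definition of $v$, applied to the
component of top degree, every nonzero $g\in\bar A$ is sent to a nonzero
constant by some composite $\bar D$ of the $\bar D_{i,b}$. Suppose that a
fraction $h=f/g$ is fixed by all the $\bar\varphi_i$. Then
$\bar Df=h\,\bar Dg$, so $h\in\bar A$. Since $\bar D_{i,b}h=0$ for $b>0$, it
follows that $h\in\kappa$. So Lemma \ref{indep} applies to the fraction field
of $\bar A$.

\smallskip\noindent\textbf{Step 2.} \emph{The space
$V_k=\{f\in\bar A:\deg_t\bar\varphi_i(f)\le k\text{ for all }i\}$ has
dimension at most $(k+1)^n$.}
For $k=0$ we have just proved this. Let $k\ge1$, and let $W\subset V_k$ be a
finite-dimensional subspace containing $1$. Let $W^j$ be the span of the
products of $j$ elements of $W$. For large $j$, the function $\dim W^j$ is a
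polynomial of degree $e\le n$.

Put $a=\lfloor(q-1)/k\rfloor$. By Lemma \ref{indep}, the products $fg^q$ are
linearly independent when $f$ runs through a basis of $W^a$ and $g$ through a
basis of $W$. Therefore
\begin{equation}\label{prod}
\dim W^a\cdot\dim W\le\dim W^{a+q}.
\end{equation}
Letting $q\to\infty$ gives $\dim W\le(k+1)^e$.

\smallskip\noindent\textbf{Step 3.} \emph{Initial forms of sections.}
Filter $H^0(\cG)$ by the least value of $v$ on the components of a section,
and let $\bar\sigma\in\bar A^s$ be the initial form of $\sigma$. The entries
of $Q_i-\mathrm{id}$ have positive order, so $Q_i^{-1}\varphi_i(\sigma)$ has
initial form $\bar\varphi_i(\bar\sigma)$. By (\ref{poly}), the components of
$\bar\sigma$ lie in $V_k$. The initial forms span a space of dimension
$h^0(\cG)$, so Step 2 gives the result.
\end{proof}

We shall also use the canonical filtration of a Frobenius direct image
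(compare \cite{Su}).

\begin{lemma}\label{filt}
Let $\cE$ be a vector bundle on $Z$, and let $c:\PP^1\to Z$ satisfy
$c^*\cE=\bigoplus\OO(a_l)$ and $c^*T_Z=\bigoplus\OO(b_j)$. Then
$F^*c^*F_*\cE$ has a filtration whose quotients are line bundles of degrees
\[
a_l-\sum_j\beta_jb_j,\qquad \beta\in\{0,\dots,q-1\}^n .
\]
In particular, if $\cE$ has type $\le mq-1$ for a web, then $F_*\cE$ has type
$\le m-1$. Moreover $c_1(F_*L)\equiv q^{n-1}\big(L+\frac{q-1}2K\big)$ for
every line bundle $L$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of the diagonal, and let $I^{[q]}$ be generated by the
$q$-th powers of its sections. Then
$F^*F_*\cE=\mathrm{pr}_{1*}(\mathrm{pr}_2^*\cE\otimes\OO/I^{[q]})$. Filter it
by the powers of $I$. The graded sheaf is the tensor product of $\cE$ with
the quotient of $\operatorname{Sym}\Omega_Z$ by the $q$-th powers of
$1$-forms. All the assertions follow, the last one by the splitting
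principle.
\end{proof}

\section{Bounds for the degree}

\begin{prop}\label{adj}
Let $Z$ be a complex projective manifold of dimension $n$ with a web, and let
$M$ be a line bundle of type $\le k$, with $k\ge0$.

(i) We have $h^0(M)\le(k+1)^n$. If $M$ is nef, then $M^n\le n!\,k^n$.

(ii) If $M$ is globally generated and $M^n=\theta\,n!\,k^n>0$, then for
$jk\ge2$
\[
(2-1/\theta)(jk-1)^n\le h^0(K+jM)\le(jk-1)^n .
\]
These inequalities also hold, for all such $j$ at once, on a reduction with
$p>k$.
\end{prop}

\begin{proof}
It is enough to work on a reduction. Part (i) and the upper bound in (ii)
follow from Proposition \ref{bundle}, applied to the multiples of $M$ and to
$K+jM$.

For the lower bound take $q\equiv1\pmod k$, and put $a=(q-1)/k$ and
$V=H^0(aM)$. Then $\dim V=\theta q^n+o(q^n)$. By Corollary \ref{inj}, the map
$V\otimes\OO\to F_*\OO(aM)$ is injective. Apply
$\mathcal Hom(\,\cdot\,,\OO(K+jM))$ and duality for the finite map $F$. We
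get a generically surjective map
\begin{equation}\label{trace}
F_*\OO\big(K+(jq-a)M\big)\longrightarrow V^*\otimes\OO(K+jM).
\end{equation}
The line bundle $K+(jq-a)M$ has type $\le(jk-1)q-1$. By Lemma \ref{filt}, the
source of (\ref{trace}) has type $\le jk-2$. The kernel has rank
$q^n-\dim V$, and Proposition \ref{bundle} bounds its sections. Counting
sections in (\ref{trace}), dividing by $q^n$ and letting $q\to\infty$, we
find
\[
\theta(jk-1)^n\le\theta\,h^0(K+jM)+(1-\theta)(jk-1)^n .\qedhere
\]
\end{proof}

Part (i) gives the inequality of Theorem \ref{main} for $r=1$. The next
proposition gives it for the other values of $r$.

\begin{prop}\label{cone}
Let $X$ be line-connected, with $r\ge2$. Then $d\le n!/r!$. If
$d>\frac r{r+1}\cdot\frac{n!}{r!}$, then for general $x$ the cone $\cC_x$ is
the union of one linear space of dimension $r$ and finitely many linear
spaces of dimension $1$.
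\end{prop}

\begin{proof}
Let $e_1$ be a general point of an $r$-dimensional component $C$ of $\cC_x$,
and let $P$ be the tangent space to $C$ at $e_1$. Choose a basis of $T_xX$
with $P=\langle e_1,\dots,e_r\rangle$, and put $I=\{1,\dots,r\}$.

Call $\cC_x$ \emph{special} if it is not a union as in the statement. In that
case we make further choices. Let $C'=C$ if $C$ is not linear; otherwise let
$C'$ be another component of dimension $\ge2$. Let $e'\in C'$ be general,
with tangent space $P'$. Since $\dim C'\le r$, a general pair $(e_1,e')$
satisfies $e'\notin P$ and $e_1\notin P'$. Take a $2$-dimensional subspace of
$P'$ containing $e'$. We can choose the basis so that $e_{r+1}=e'$ and this
subspace is $\langle e_{r+1},e_j\rangle$, with $j=2$ or $j=r+2$. Put
$I'=\{r+1,j\}$.

These choices can be made algebraically in $x$ after an \'etale base change.
So the same configuration exists at a general point $x$ of a reduction. We
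work there, with $q=p>n$ and with local coordinates $x_i$ dual to the $e_i$.

By Corollary \ref{inj}, the space $V=H^0((p-1)H)$ injects into
\[
\OO_x/\mathfrak m_x^{[p]}=\kappa[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).
\]
Let $\bar V$ be the graded space spanned by the forms of lowest degree of its
elements.

\smallskip\noindent\textbf{Claim.} \emph{$\bar V$ is stable under the partial
derivatives.}

This is Cartan's argument for fundamental forms. Let $f_1,\dots,f_l$ be a
basis of $V$, viewed as functions near $x$, and let $f\in V$ have order $m$
in the truncated ring. As $x$ is general, the elements of order $\ge m$ at
the nearby points form a subbundle of $V\otimes\OO$. So there are local
functions $c_h$ with $f=\sum c_h(x)f_h$ and $\sum c_h\partial^\alpha f_h=0$
for $|\alpha|<m$. Differentiating these identities shows that
$g=-\sum(\partial_ic_h)(x)f_h\in V$ satisfies
$\partial^\alpha g(x)=\partial^\alpha\partial_if(x)$ for $|\alpha|<m$. This
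proves the Claim.

\smallskip

Give weight $0$ to $x_1$, and also to $x_{r+1}$ in the special case. Give
weight $1$ to the other variables. The \emph{leading exponent} of a form is
the lexicographically first among its exponents of lowest weight. Let
$\Lambda\subset\{0,\dots,p-1\}^n$ be the set of leading exponents of the
forms in $\bar V$. Then $|\Lambda|=\dim V$. By the Claim, $\alpha\in\Lambda$
and $0\le\beta\le\alpha$ imply $\beta\in\Lambda$.

A form $g\in\bar V$ of degree $p$ comes from a section vanishing to order $p$
at $x$, whose Taylor form of degree $p$ is $g+\sum\lambda_ix_i^p$. This
section has degree $p-1$ on lines, so it vanishes on every line through $x$.
Imposing $\lambda_1=\dots=\lambda_n=0$, we see that the forms in a subspace
of $\bar V_p$ of codimension $\le n$ vanish on $\cC_x$.

Evaluate such a form on arcs $e_1+\varepsilon w+O(\varepsilon^2)$ in $C$,
with $w\in\langle e_2,\dots,e_r\rangle$. We find that its part of lowest
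weight vanishes on $P$, so its leading exponent is not supported in $I$.
Hence at most $n$ elements of $\Lambda$ have degree $p$ and support in $I$.
In the special case, arcs $e_{r+1}+\varepsilon\lambda e_j+O(\varepsilon^2)$
in $C'$ give the same conclusion for $I'$.

Suppose that $\alpha\in\Lambda$ has all its coordinates $\ge n$, and that
$\sum_{i\in I}\alpha_i\ge p+n$. Choose $\beta\le\alpha$ supported in $I$, of
degree $p+n$, with two coordinates $\ge n$. Subtracting $(h,n-h)$ from these
two coordinates, for $0\le h\le n$, gives $n+1$ elements of $\Lambda$ of
degree $p$ supported in $I$. This is impossible, and the same applies to
$I'$. Therefore
\[
|\Lambda|\le\operatorname{vol}(\Delta)\,p^n+O(p^{n-1}),
\]
with a constant depending only on $n$. Here $\Delta\subset[0,1]^n$ is defined
by $\sum_I\alpha_i\le1$ and, in the special case, also by
$\sum_{I'}\alpha_i\le1$.

The first condition alone gives volume $1/r!$. The second multiplies it by
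$r/(r+1)$ if $j=2$, and by $1/2$ if $j=r+2$. On the other hand, $|\Lambda|$
is at least the value of $h^0((p-1)H)$ in characteristic zero, which is
$dp^n/n!+O(p^{n-1})$. Letting $p\to\infty$ proves both assertions.
\end{proof}

\section{Finitely many lines pass through a general point}

Both cases of Theorem \ref{main} rest on the following description of
equality in Proposition \ref{adj}(i).

\begin{thm}\label{rigid}
Let $Z$ be a complex projective manifold of dimension $n$ with a web, and let
$M$ be a line bundle of type $\le k$, with $k\ge1$. Assume one of the
following:

(a) $M$ is globally generated and $M^n=n!\,k^n$;

(b) $h^0(M)=(k+1)^n$.

\noindent Then $|M|$ maps $Z$ birationally onto a complete flag variety
$\FF$, embedded by $|\OO(k)|$. The curves of the web map isomorphically onto
lines of $\FF$, and every family of lines occurs in this way.
\end{thm}

We use three published results.

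\begin{itemize}
\item \cite[Theorem 1.1]{AHIY}, which extends a theorem of Kunz. \emph{A
noetherian local ring of characteristic $p$ is regular if it has a nonzero
finite module whose Frobenius direct image has finite flat dimension.}

\item \cite[Theorem A.1]{OSW}. \emph{Suppose that a complex projective
manifold of Picard number $l$ has $l$ linearly independent $K$-negative
extremal rays whose contractions are smooth with fibres $\PP^1$. Then it is a
complete flag variety.}

\item Kneser's theorem \cite[Theorem 5.5]{TV}. \emph{If $\Lambda$ is a
nonempty subset of a finite abelian group and $\Gamma$ is the stabilizer of
$\Lambda+\Lambda$, then $|\Lambda+\Lambda|\ge2|\Lambda|-|\Gamma|$.}
\end{itemize}

\begin{proof}[Proof of Theorem \ref{rigid}]
In the first three steps we assume (a). The Stein factorization of the map
given by $|M|$ is a birational morphism $g:Z\to\bar Z$, with $\bar Z$ normal
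and $M=g^*\bar M$ for an ample $\bar M$.

\smallskip\noindent\textbf{Step 1.} \emph{$\bar Z$ is a Fano manifold.}

Take a reduction with $p>k$ and $p\equiv-1\pmod k$. Proposition \ref{adj}
with $\theta=1$ gives $h^0(K+jM)=(jk-1)^n$ for $jk\ge2$. The sheaves
$R^ig_*\omega_Z$, $i>0$, are supported in codimension $\ge2$. So by
Riemann--Roch
\[
h^0(K+jM)=\frac{M^n}{n!}j^n+\frac{K\cdot M^{n-1}}{2(n-1)!}j^{n-1}+O(j^{n-2}).
\]
Comparing coefficients, we get $(kK+2M)\cdot M^{n-1}=0$.

Now let $q=p$ and $L=K+\frac{p+1}kM$. This line bundle has type $\le p-1$,
and $h^0(L)=p^n$. Corollary \ref{inj} gives an injection
$\OO^{p^n}\to F_*L$ between bundles of the same rank. By Lemma \ref{filt},
its determinant vanishes on a divisor numerically proportional to
\[
L+\frac{p-1}2K=\frac{p+1}{2k}(kK+2M).
\]
This effective divisor has intersection zero with $M^{n-1}$, so it is
$g$-exceptional.

The map $g$ is an isomorphism over an open set $\bar Z^\circ$ whose
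complement has codimension $\ge2$. Let $\bar L$ be the reflexive extension of
$L|_{\bar Z^\circ}$. Then $F_*\bar L$ is trivial on $\bar Z^\circ$, hence on
$\bar Z$. By \cite{AHIY}, $\bar Z$ is smooth. Lemma \ref{filt} on $\bar Z$
now gives
\[
-K_{\bar Z}\equiv\frac2k\bar M,\qquad \bar L\equiv\frac{p-1}k\bar M .
\]
Smoothness and ampleness are open conditions, so the complex variety $\bar Z$
is also a Fano manifold.

\smallskip\noindent\textbf{Step 2.} \emph{An irreducible curve
$C\subset\bar Z$ with $\bar M\cdot C\le k$ is smooth and rational, has
$\bar M\cdot C=k$, and has trivial normal bundle.}

Include $C$ among the data to be reduced in Step 1. By semicontinuity it is
enough to prove the assertion on the reduction. Since $F_*\bar L$ is trivial,
$H^0(\bar L)$ maps onto $\bar L/\mathfrak m_x^{[p]}\bar L$ at every point
$x$, hence onto $\bar L/\mathfrak m_x^p\bar L$. Taking for $x$ a smooth point
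of $C$, we get $h^0(\bar L|_C)\ge p$, while $\bar L\cdot C\le p-1$. This
forces $\bar L\cdot C=p-1$ and $C\simeq\PP^1$. Hence $\bar M\cdot C=k$, and
the normal bundle $N_C$ has degree $-K_{\bar Z}\cdot C-2=0$.

Let $J$ be the ideal of $C$, let $C'$ be the subscheme defined by $J^{[p]}$,
and let $f:C'\to C$ be the restriction of $F$. The line bundle
$L'=\bar L|_{C'}\otimes f^*\OO_C(-1)$ has degree $-1$ on $C$, and
$f_*L'=\OO_C(-1)^{p^n}$. So $H^1(L')=0$. Since $J^{[p]}\subset J^2$, also
$H^1(L'/J^2L')=0$. The sequence
\[
0\to N_C^*(-1)\to L'/J^2L'\to\OO_C(-1)\to0
\]
gives $H^1(N_C^*(-1))=0$. Thus $N_C$ has no positive summand, and it is
trivial.

\smallskip\noindent\textbf{Step 3.} \emph{$\bar Z$ is a complete flag
variety.}

By Step 2, the curves of the web map isomorphically onto curves
$C_i\subset\bar Z$ of degree $k$. Let $S_i$ be the component of the Hilbert
scheme containing $C_i$. By Step 2 again, the cycle of any member of $S_i$ is
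a single smooth rational curve with trivial normal bundle. The member equals
this curve, since both have Euler characteristic $1$. So $S_i$ is smooth, and
its universal family is finite and \'etale over $\bar Z$. Fano manifolds are
simply connected \cite{De}. Hence we obtain smooth $\PP^1$-fibrations
$\pi_i:\bar Z\to S_i$. Each is the contraction of the $K$-negative extremal
ray spanned by $C_i$.

The classes of the $C_i$ span $N_1(\bar Z)$. To see this, let $D$ be a line
bundle of degree zero on all of them, so that $D$ is a pull-back from each
$S_i$. Among the subvarieties through a fixed general point on which $D$ is
numerically trivial, choose $T$ of maximal dimension. Then $D$ is numerically
trivial on the irreducible variety $\pi_i^{-1}\pi_i(T)$, which must equal
$T$. So $T$ is tangent to the $\delta_i$ and to their brackets, and
$T=\bar Z$.

We can therefore choose a basis of $N_1(\bar Z)$ among the $C_i$, and
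\cite{OSW} gives $\bar Z=\FF$. As $-K_{\bar Z}\cdot C_i=2$, the $C_i$ are
lines. They span $N_1(\FF)$, so all the families of lines occur and
$\bar M=\OO(k)$.

\smallskip\noindent\textbf{Step 4.} \emph{Case (b) reduces to case (a).}

Blow up $Z$ and replace $M$ by its moving part, so that $M$ is globally
generated. It still has type $\le k$. Take a reduction with $p>n!\,k^n$, and
identify $H^0(M)$ with a subspace $W\ni1$ of $\cK=\kappa(Z)$. Put
$a=\lfloor(q-1)/k\rfloor$.

By Corollary \ref{inj}, inequality (\ref{prod}) holds for $W$. Since
$\dim W=(k+1)^n$, it forces the image of $Z$ under $|M|$ to have dimension
$n$. So $\dim W^j\sim\lambda j^n$, where $1\le n!\,\lambda\le M^n$. The two
sides of (\ref{prod}) then differ by $o(q^n)$.

Let $S$ and $S'$ be the $\cK^q$-spans of $W^a$ and $W^{a+q}$. The products
used to prove (\ref{prod}) lie in $S$. Taking dimensions over $\cK^q$, we get
\begin{equation}\label{small}
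\dim S=\lambda k^{-n}q^n+o(q^n),\qquad \dim S'=\dim S+o(q^n).
\end{equation}
Moreover $S\cdot S\subset S'$, because $2a\le a+q$.

Let $\nu:\cK^*\to\ZZ^n$ be the lexicographic valuation defined by local
coordinates at a point. Let $\Lambda$ and $\Lambda'$ be the images in
$(\ZZ/q)^n$ of the nonzero elements of $S$ and $S'$. We have
$|\Lambda|=\dim S$. Indeed, elements whose values are distinct modulo $q$ are
independent over $\cK^q$. Conversely, in the basis $x^\alpha$,
$0\le\alpha_i<q$, of $\cK$ over $\cK^q$, every nonzero element of $S$ has a
nonzero coordinate with index in $\Lambda$. Likewise $|\Lambda'|=\dim S'$,
and $\Lambda+\Lambda\subset\Lambda'$.

If $\Lambda+\Lambda$ is not the whole group, its stabilizer has at most
$q^n/p$ elements. Kneser's theorem then gives $\dim S'\ge2\dim S-q^n/p$. For
large $q$ this contradicts (\ref{small}), since $\lambda k^{-n}>1/p$. Hence
$\dim S'=q^n$, so $\lambda=k^n$ and $M^n\ge n!\,k^n$. Equality holds by
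Proposition \ref{adj}(i).
\end{proof}

Taking $M=kH$, we obtain at once:

\begin{cor}
The Hilbert function of a line-connected $n$-fold $X$ satisfies
$h_X(k)\le(k+1)^n$. If equality holds for one $k\ge1$, then $X$ is isomorphic
to a complete flag variety. In particular, the linear span of $X$ has
dimension at most $2^n-1$, with equality only for $X=\FF$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{main} for $r=1$]
Put $\theta=d/n!$. Condition (\ref{range}) says that
$2-1/\theta>1-2^{-n}$. Proposition \ref{adj}(ii), with $M=H$ and $k=1$, gives
\[
h^0(K+2H)=1,\qquad h^0(K+3H)=2^n .
\]
The line bundle $K+3H$ has type $\le1$. By Theorem \ref{rigid}(b), it maps
$Z$ birationally onto some $\FF\subset\PP^{2^n-1}$. Multiplication by a
nonzero section of $K+2H$ embeds $H^0(H)$ in $H^0(K+3H)$. So the birational
map $\FF\dashrightarrow X$ is given by linear forms.
\end{proof}

\begin{example}\label{ex}
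For $n\ge4$, the projection of $\FF$ from one of its points is birational,
because $\FF$ is cut out by quadrics. Its image has degree $n!-1$, which lies
in the range (\ref{range}).

On the other hand, let $V_5$ be a smooth threefold linear section of
$\mathbf G(1,4)$. Its lines form one irreducible family, with $\mu=3$. For
$n\ge3$ the Segre product $V_5\times(\PP^1)^{n-3}$ is line-connected, with
$r=1$ and $d=\frac56\,n!$. It is not a birational projection of a flag
variety. Indeed, such a projection is connected by families having exactly
one line through a general point. Here the only such families come from the
factors $\PP^1$.
\end{example}

\medskip\noindent\textbf{The case $n=3$.}

\begin{proof}[Proof of Theorem \ref{three}]
Since $\mu>1$, the foliation $\cF$ has rank at least $2$. If the rank were
$2$, the general leaf would be a doubly ruled surface other than a plane,
hence a quadric. This is excluded, so $X$ is line-connected and $d\le6$.

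The Albanese map of $Z$ contracts the lines, so it is constant and
$H^1(\OO_Z)=0$. Let $S\subset Z$ and $C\subset S$ be general members of $|H|$
and $|H_S|$. By Kawamata--Viehweg vanishing, $H^1(K+H)=H^2(-H)=0$. Hence
$H^1(\OO_S)=H^1(K_S)=0$, and the restriction maps
\[
H^0(K+2H)\to H^0(K_C),\qquad H^0(H)\to H^0(H_C)
\]
are onto. Since $K+2H$ has type $\le0$, Proposition \ref{adj}(i) shows that
$C$ has genus $0$ or $1$.

Let $X'$ be the image of $Z$ under the complete system $|H|$. Then $X'\to X$
is a finite birational projection, so $X'$ has the same $d$ and the same
$\mu$. It is not a cone, because a cone with $\mu>1$ contains a plane through
its general point.

If $C$ is rational, $X'$ has minimal degree. By \cite{EH} it is then $\PP^3$,
a quadric, or a scroll in planes, and $\mu=\infty$. So $C$ is elliptic, and
the general curve section of $X'$ is an elliptic normal curve of degree
$d\ge3$. This curve is arithmetically Gorenstein. Hence so is $X'$, with the
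same graded Betti numbers.

For $d=3$ we get a cubic, and for $d=4$ an intersection of two quadrics. For
$d=5$, by \cite{BE}, $X'\subset\PP^6$ is defined by the Pfaffians of order
$4$ of a skew $5\times5$ matrix of linear forms. The corresponding map
$\CC^7\to\bigwedge^2\CC^5$ is injective, as $X'$ is not a cone. So $X'$ is a
linear section of $\mathbf G(1,4)$.

In these three cases the finite set of lines through a general point is,
respectively, an intersection of a plane conic and a plane cubic, an
intersection of two conics, and a linear section of $\PP^1\times\PP^2$. This
gives $\mu\le6$, $4$ and $3$.

For $d=6$, Theorem \ref{rigid}(a) shows that $X'$ is a complete flag variety
of dimension three. These are the varieties in cases 4 and 5.
\end{proof}

\section{Infinitely many lines pass through a general point}

In this section $X$ is line-connected, $r\ge2$, and (\ref{range}) holds. If
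$r=n$, then $X$ is a linear space. So we assume $m=n-r\ge1$. With
$\theta=d\,r!/n!$, condition (\ref{range}) reads
\begin{equation}\label{eps}
(1/\theta-1)(r+1)^n<1 .
\end{equation}
In particular $\theta>r/(r+1)$ and $\theta>5/6$.

By Proposition \ref{cone}, a general point of $X$ lies on exactly one
$r$-plane of $X$, and on finitely many lines outside it. We call these lines
\emph{isolated}. Let $T$ be a resolution of the $m$-dimensional variety
parametrizing the $r$-planes, and let $E$ be the tautological quotient bundle
of rank $r+1$ on $T$. As a resolution of $X$ we take $\pi:Z=\PP(E)\to T$, so
that $\pi_*\OO(jH)=S^jE$.

The images of the isolated lines span a distribution on $T$. The foliation
that it generates has full rank, because its inverse image contains $\cF$.
Choosing finitely many of these lines over the algebraic closure of $\CC(T)$,
we obtain a web on $T$. Each curve $c$ of this web is the restriction of
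$\pi$ to a general isolated line $\ell\subset Z$.

The curve $\ell$ is free and has no deformations fixing a general point, so
$N_\ell$ is trivial. The bundle $T_{Z/T}|_\ell$ injects into $N_\ell$, hence
equals $\bigoplus_{i=1}^r\OO(-a_i)$ with $a_i\ge0$. Put $a=\sum a_i$. The
relative Euler sequence gives
\begin{equation}\label{split}
c^*E=\OO(1)\oplus\bigoplus_{i=1}^r\OO(1+a_i),\qquad K_T\cdot c=-2-a .
\end{equation}
Set $M=K_T+\det E$. The proof is based on three lemmas.

\begin{lemma}\label{zero}
For every curve $c$ of the web on $T$ we have $a=0$. Thus
$c^*E=\OO(1)^{r+1}$ and $M\cdot c=r-1$.
\end{lemma}

\begin{lemma}\label{count}
We have $h^0(M)=r^m$ and $h^0(E\otimes M)=(r+1)^{m+1}$.
\end{lemma}

\begin{lemma}\label{triv}
Let $\cG$ be a reflexive sheaf of rank $s$ on a complete flag variety $\FF$
of dimension $m$. Assume that $\cG$ is trivial on the general line of each
family, and that $h^0(\cG(k))\ge s(k+1)^m$ for some $k\ge0$. Then $\cG$ is
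trivial.
\end{lemma}

We first show how they give the theorem.

\begin{proof}[Proof of Theorem \ref{main} for $r\ge2$]
By Lemmas \ref{zero} and \ref{count}, Theorem \ref{rigid}(b) applies to
$(T,M)$ with $k=r-1$. After blowing up $T$ and pulling back $E$ and $M$, we
have a birational morphism $T\to\FF$. It is an isomorphism over an open set
$\FF^\circ$ whose complement has codimension $\ge2$. The general line of each
family lies in $\FF^\circ$ and is a curve of the web.

By Lemma \ref{zero}, $M=\OO(r-1)$ on $\FF^\circ$, and the reflexive extension
$\cG$ of $E|_{\FF^\circ}(-1)$ is trivial on general lines. By Lemma
\ref{count},
\[
h^0(\cG(r))\ge h^0(E\otimes M)=(r+1)(r+1)^m .
\]
Lemma \ref{triv} now gives $E|_{\FF^\circ}=\OO(1)^{r+1}$. So $Z$ is
birational to $\PP^r\times\FF$, and $H^0(Z,H)=H^0(T,E)$ becomes a subspace of
$H^0(\PP^r\times\FF,\OO(1,1))$. This says that $X$ is a birational projection
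of the Segre product.
\end{proof}

In the next two proofs we work on a reduction and put $V=H^0(Z,(q-1)H)$. Then
$\dim V=\theta q^n/r!+o(q^n)$. By Corollary \ref{inj}, applied to a web of
lines on $Z$, the map
\begin{equation}\label{onT}
V\otimes\OO_T\to F_*S^{q-1}E
\end{equation}
is injective.

\begin{proof}[Proof of Lemma \ref{zero}]
The bundle $\cE=c^*F_*S^{q-1}E$ has rank $R=q^n/r!+o(q^n)$. Since $c$ passes
through a general point, (\ref{onT}) shows that at most $(1-\theta+o(1))R$ of
its summands are negative.

By Lemma \ref{filt} and (\ref{split}), each summand $\OO(e)$ satisfies
$qe\ge-(q-1)(1+a)$, so $e\ge-a$. The same lemma gives
\[
\frac{\deg\cE}R=\frac{q-1}q\Big(1+\frac a{r+1}-\frac{2+a}2\Big)
=-\frac{q-1}q\cdot\frac{a(r-1)}{2(r+1)} .
\]
Letting $q\to\infty$, we obtain
\[
\frac{a(r-1)}{2(r+1)}\le(1-\theta)\,a .
\]
The left side is at least $a/6$, while $1-\theta<1/6$. Hence $a=0$.
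\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
For $j\ge r+1$ put $\cA_j=\pi_*\OO(K+jH)=S^{j-r-1}E\otimes M$. This bundle
has rank $\binom{j-1}r$, and by Lemma \ref{zero} it has type $\le j-2$. Fix
$b\ge r$. Take the map (\ref{trace}) for the line bundle $H$, with $k=1$ and
$j=b+1$, and push it down to $T$:
\begin{equation}\label{push}
F_*\cA_{bq+1}\longrightarrow V^*\otimes\cA_{b+1}.
\end{equation}

This map is generically surjective. Indeed, on the generic fibre of $\pi$,
which is a projective space, $F_*\OO(q-1)$ is a sum of line bundles of degree
$\le0$. By (\ref{onT}), $V\otimes\OO$ is a direct summand of its trivial
part. So (\ref{trace}) is a split surjection on the generic fibre, and is
surjective on its sections.

The kernel of (\ref{push}) therefore has rank
$\big(b^r-\theta\binom br\big)q^n/r!+o(q^n)$. The source has type $\le b-1$
by Lemma \ref{filt}, and its space of sections has dimension
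$h^0(K+(bq+1)H)=\theta b^nq^n/r!+o(q^n)$. Proposition \ref{bundle} on $T$
gives, in the limit,
\[
\theta b^n\le\theta\,h^0(\cA_{b+1})+\Big(b^r-\theta\binom br\Big)b^m .
\]
Together with the same proposition for $\cA_{b+1}$, this yields
\[
\binom br b^m-(1/\theta-1)\,b^n\le h^0(\cA_{b+1})\le\binom br b^m .
\]
For $b=r$ and $b=r+1$, the two bounds differ by less than $1$, by
(\ref{eps}). Since $\cA_{r+1}=M$ and $\cA_{r+2}=E\otimes M$, the lemma holds
on the reduction. We may choose the reduction to preserve these two
dimensions, so it holds over $\CC$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{triv}]
Choose a general point $y\in\FF$. Identify a big cell containing $y$ with a
maximal unipotent group $U$, so that $y$ is the identity. The lines through
$x\in U$ are the curves $t\mapsto x\exp(te_i)$, where the $e_i$ are the
simple root vectors of $U$. They form a web, with
$\varphi_i(f)=f(x\exp(te_i))$.

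Take $G$ of adjoint type, and let $\tau$ be the one-parameter subgroup which
fixes $y$, normalizes $U$, and has weight $1$ on each $e_i$. It gives
$\CC[U]$ a positive grading, for which the $\varphi_i$ are homogeneous when
$\deg t=1$. The complement of $U$ is a reduced divisor in $|\OO(1)|$. The
general line of the $i$-th family meets it transversally at $t=\infty$, at a
general point of its $i$-th component. Hence
\[
R_j:=H^0(\OO(j))=\{f\in\CC[U]:\deg_t\varphi_i(f)\le j\text{ for all }i\},
\]
and this is a graded subspace of $\CC[U]$.

Trivialize $\cG$ near $y$, and filter $\Gamma_j=H^0(\cG(j))$ by the lowest
degree, for this grading, in the Taylor expansion at $y$. The lines through
$y$ are general, so (\ref{poly}) holds near $y$ for $\cG(j)$, with degree
$\le j$. As in Step 3 of the proof of Proposition \ref{bundle}, we get
$\operatorname{gr}\Gamma_j\subset R_j^{\oplus s}$. By assumption, equality
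holds for $j=k$. It then holds for all $j\ge k$, because $R_kR_{j-k}=R_j$.

The Rees module of $\bigoplus_{j\ge k}\Gamma_j$ is therefore generated in
degree $k$, by the graded Nakayama lemma. It defines a coherent sheaf on
$\FF\times\mathbf A^1$, flat over $\mathbf A^1$. Its fibre over $0$ is
$\OO^s$, and its other fibres are translates of $\cG$ under $\tau$. Since
$H^1(\OO_\FF)=0$, the $s$ generating sections of the central fibre extend to
the nearby fibres and trivialize them. Hence $\cG$ is trivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} {\sc H. H. Andersen}: {\it The Frobenius morphism on the
cohomology of homogeneous vector bundles on $G/B$}, Ann. of Math. {\bf 112}
(1980), 113--121.

\bibitem{AHIY} {\sc L. Avramov -- M. Hochster -- S. Iyengar -- Y. Yao}:
{\it Homological invariants of modules over contracting endomorphisms}, Math.
Ann. {\bf 353} (2012), 275--291.

\bibitem{Be} {\sc A. Bella\"{\i}che}: {\it The tangent space in
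sub-Riemannian geometry}, Progr. Math. {\bf 144}, Birkh\"auser, 1996, 1--78.

\bibitem{BK} {\sc M. Brion -- S. Kumar}: Frobenius splitting methods in
geometry and representation theory, Birkh\"auser, 2005.

\bibitem{BE} {\sc D. Buchsbaum -- D. Eisenbud}: {\it Algebra structures for
finite free resolutions, and some structure theorems for ideals of
codimension 3}, Amer. J. Math. {\bf 99} (1977), 447--485.

\bibitem{De} {\sc O. Debarre}: Higher-dimensional algebraic geometry,
Springer, 2001.

\bibitem{EH} {\sc D. Eisenbud -- J. Harris}: {\it On varieties of minimal
degree (a centennial account)}, Proc. Sympos. Pure Math. {\bf 46} (1987),
Part 1, 3--13.

\bibitem{Fu} {\sc T. Fujita}: {\it Remarks on quasi-polarized varieties},
Nagoya Math. J. {\bf 115} (1989), 105--123.

\bibitem{Ha} {\sc W. Haboush}: {\it A short proof of the Kempf vanishing
theorem}, Invent. Math. {\bf 56} (1980), 109--112.

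\bibitem{Hw} {\sc J.-M. Hwang}: {\it A bound on the number of curves of a
given degree through a general point of a projective variety}, Compos. Math.
{\bf 141} (2005), 703--712. Numbering as in arXiv:math/0407311.

\bibitem{La} {\sc J. M. Landsberg}: {\it Lines on projective varieties}, J.
reine angew. Math. {\bf 562} (2003), 1--3.

\bibitem{MP} {\sc E. Mezzetti -- D. Portelli}: {\it On threefolds covered by
lines}, Abh. Math. Sem. Univ. Hamburg {\bf 70} (2000), 211--238.

\bibitem{OSWW} {\sc G. Occhetta -- L. E. Sol\'a Conde -- K. Watanabe --
J. A. Wi\'sniewski}: {\it Fano manifolds whose elementary contractions are
smooth $\PP^1$-fibrations: a geometric characterization of flag varieties},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 17} (2017), 573--607.

\bibitem{OSW} {\sc G. Occhetta -- L. E. Sol\'a Conde -- J. A. Wi\'sniewski}:
{\it Flag bundles on Fano manifolds}, J. Math. Pures Appl. {\bf 106} (2016),
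651--669; arXiv:1601.07299.

\bibitem{Se} {\sc B. Segre}: {\it Sulle $V_n$ contenenti pi\`u di
$\infty^{n-k}S_k$}, I and II, Lincei Rend. Sc. fis. mat. e nat. {\bf 5}
(1948), 193--197 and 275--280.

\bibitem{Su} {\sc X. Sun}: {\it Direct images of bundles under Frobenius
morphism}, Invent. Math. {\bf 173} (2008), 427--447.

\bibitem{TV} {\sc T. Tao -- V. Vu}: Additive combinatorics, Cambridge
University Press, 2006.

\end{thebibliography}
\end{document}
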